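\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Jalg}{\cJ_{\mathrm{alg}}}
\newcommand{\cer}{\mathfrak{z}}
\newcommand{\define}[1]{\emph{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{The Ceresa cycle of a cyclic trigonal curve}
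\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are non-hyperelliptic curves of genus four whose Ceresa cycle is
algebraically trivial with integer coefficients. We also determine the order of the
Ceresa cycle in the Griffiths group for every Picard curve.
\end{abstract}
\maketitle

\section{Introduction}

This note is about the exceptions to a theorem of Ceresa \cite{Ceresa}: a very general
complex curve $C$ of genus at least three is not algebraically equivalent, in its
Jacobian $J$, to its image $C^-$ under $-1$. We prove the following result on the
\define{Ceresa cycle} $\cer = C - C^-$.

\begin{thm} \label{thm:main}
Let $\cT \subset M_4$ be the three-dimensional locus of curves $y^3 = f_1(x)/f_2(x)$,
where $f_1$ and $f_2$ are cubic polynomials and $f_1 f_2$ has six distinct roots.
\begin{enumerate}
\item[(a)] For every member of $\cT$, the cycle $3\cer$ is algebraically trivial.
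\item[(b)] The cycle $\cer$ itself is algebraically trivial along countably many
algebraic curves in $\cT$, whose union is dense in $\cT$ for the classical topology.
\item[(c)] For a very general member of $\cT$, the cycle $\cer$ is not algebraically
trivial.
\end{enumerate}
\end{thm}

When $C$ is hyperelliptic, $C^-$ is a translate of $C$. It is an old question whether
the algebraic triviality of $\cer$ characterizes hyperelliptic curves; in genus three it
was asked by Clemens \cite[Question~8.5]{Hain}, and its history is discussed in
\cite[\S1]{BLLS}. A trigonal curve of genus four is never hyperelliptic, so the answer
in that genus is negative.

\begin{cor}
There are non-isotrivial families of non-hyperelliptic curves of genus four in which
every member $C$ is algebraically equivalent to $C^-$.
\end{cor}

Let us fix the terminology. Varieties are defined over $\CC$, and cycles have integer
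coefficients unless we say otherwise. For $X$ smooth and projective, the
\define{Griffiths group} $\Griff_1(X)$ is the group of homologically trivial $1$-cycles
modulo algebraic equivalence, which we denote by $\sim$. The Abel--Jacobi map $\AJ$ takes
values in the intermediate Jacobian
\[
	\cJ(X) = H_3(X, \RR) / H_3(X, \ZZ),
\]
and maps the algebraically trivial cycles onto a subtorus $\Jalg(X)$. The class of $\cer$
in $\Griff_1(J)$ does not depend on the point used to embed $C$ into $J$.

The corresponding question with rational coefficients has been studied by several
authors. Bisogno, Li, Litt, and Srinivasan \cite{BLLS} and Beauville \cite{B-torsion}
found non-hyperelliptic curves for which the $\ell$-adic, respectively complex,
Abel--Jacobi image of $\cer$ is torsion. Beauville and Schoen \cite{BS} proved that
$\cer$ is torsion in $\Griff_1(J)$ for $y^3 = x^4 + x$. Further examples are due to
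Lilienfeldt and Shnidman \cite{LiS} and, also in genus four, to Qiu and Zhang \cite{QZ}.
The work closest to ours is that of Laga and Shnidman \cite{LS}, who proved that $\cer$
is torsion in $\Griff_1(J)$ for every \define{Picard curve}, meaning a curve
$y^3 = f(x)$ with $f$ a separable quartic. We use their argument below. These results do
not decide whether the torsion class is zero. (For lower bounds on the order of a related
class in the Chow group, see Shnidman and Sweeting \cite[\S14]{SS}.)

Torsion cycles of codimension two are detected by the Abel--Jacobi map, as a consequence
of the Merkurjev--Suslin theorem. That result does not apply to $\cer$ once the genus is
at least four. For trigonal curves of any genus, we obtain a substitute by moving the
cycle to the third symmetric product.

\begin{thm} \label{thm:trigonal}
Let $C$ be a trigonal curve of genus at least three. If $\cer$ has finite order in
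$\Griff_1(J)$, then this order is equal to the order of $\AJ(\cer)$ in
$\cJ(J)/\Jalg(J)$.
\end{thm}

For the curves in $\cT$, the class of $\AJ(\cer)$ in this quotient is represented by a
point of order dividing three that depends only on the topology of the covering. The
subtorus $\Jalg(J)$, on the other hand, grows along Hodge loci. We prove
Theorem~\ref{thm:main}(b) by finding Hodge loci on which it contains that point.

For Picard curves, the method gives a necessary and sufficient condition. Let
$\omega = e^{2\pi i/3}$, let $\sigma(x,y) = (x, \omega y)$, and let $E = \CC/\ZZ[\omega]$.

\begin{thm} \label{thm:picard}
Let $C$ be a Picard curve. Then $\cer$ has order $1$ or $3$ in $\Griff_1(J)$.
\begin{enumerate}
\item[(a)] If there is a morphism $\pi \colon C \to E$ with $\pi \circ \sigma = \omega \pi$
and $\deg \pi \equiv 1 \bmod 3$, then $\cer \sim 0$.
\item[(b)] If $J$ is not of CM type, the converse of \textup{(a)} holds.
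\item[(c)] If $J$ is of CM type, then $\cer \sim 0$ if and only if the period vector of
$C$ is a zero of a distinguished quadratic form, in the sense of
Section~\ref{sec:picard}.
\end{enumerate}
\end{thm}

Both orders occur, and the curve of Beauville and Schoen turns out to have a nontrivial
Ceresa cycle.

\begin{cor} \label{cor:examples}
The order of $\cer$ in $\Griff_1(J)$ is $3$ for $y^3 = x^4 + x$ and for $y^3 = x^4 + 1$.
It is $1$ for the curves
\[
	y^3 = \bigl( (x-s)^2 - 9 \bigr) \bigl( 3s x^2 + 8x + s \bigr),
	\qquad s (s^2 - 4)(3s^2 - 16) \neq 0.
\]
\end{cor}

\section{Algebraic equivalence}

For $X$ smooth and projective, let $N(X) \subseteq H_3(X, \QQ)$ be the sum of the images
of $H_1(Y, \QQ)$ under all families of $1$-cycles on $X$ parametrized by smooth
projective varieties $Y$. It suffices to use a single, possibly disconnected, curve $Y$.
The space $N(X)$ is a Hodge substructure on which all holomorphic $3$-forms vanish, and
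$\Jalg(X)$ is the image of $N(X) \otimes \RR$. Both are preserved by correspondences.

If $A$ is an abelian variety, we identify $H_k(A, \ZZ)$ with $\Lambda^k H_1(A, \ZZ)$. By
the Lefschetz theorems, any Hodge class in $H_2(A, \QQ)$ has a nonzero multiple that is
the class of a $1$-cycle. Translating that cycle shows that
\begin{equation} \label{eq:translate}
	H_1(A, \QQ) \wedge \eta \subseteq N(A)
	\quad \text{for every Hodge class $\eta \in H_2(A, \QQ)$.}
\end{equation}

The following theorem combines the results of Bloch \cite{Bloch} and of Merkurjev and
Suslin \cite[\S18]{MS}; see also \cite{Murre}.

\begin{thm} \label{thm:MS}
On a smooth projective variety, the Abel--Jacobi map is injective on the group of
homologically trivial torsion classes in $\CH^2$.
\end{thm}

Let $C$ be a curve of genus $g \geq 3$ with a base point $e$. Write $S_n$ for its $n$-th
symmetric product, and $a_n \colon S_n \to J$ for the map $D \mapsto D - ne$. The
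splitting used in the next proof goes back to Collino \cite{Collino}.

\begin{lem} \label{lem:retract}
There is a correspondence $R$ from $J$ to $S_3$, with integer coefficients, such that
$R_* a_{3*} W \sim W$ for every homologically trivial $1$-cycle $W$ on $S_3$.
\end{lem}

\begin{proof}
Let $i \colon S_m \to S_{m+1}$ be the map $D \mapsto D + e$. The finite flat maps
$S_k \times S_{m+1-k} \to S_{m+1}$ define a finite correspondence $r$ from $S_{m+1}$ to
$S_m$, given on points by
\[
	r(x_0 + \dotsb + x_m) = \sum_{I \subsetneq \{0, \dotsc, m\}} (-1)^{m - |I|}
		\Bigl[ \, \sum_{j \in I} x_j + (m - |I|) e \, \Bigr].
\]
When $x_0 = e$, the terms indexed by $I$ and $I \cup \{0\}$ cancel for every
$I \subsetneq \{1, \dotsc, m\}$, and only $[x_1 + \dotsb + x_m]$ remains. A finite
correspondence is determined by its values at general points, so $r \circ i$ is the
identity. By iteration, the inclusion $i \colon S_3 \to S_n$ has a left inverse $r$ among
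integral correspondences, for every $n \geq 3$.

Take $n \geq 2g-1$. Then $a_n$ is the projectivization of a vector bundle, with fibers of
dimension $d = n - g$; let $\xi$ be the hyperplane class. By the projective bundle
formula,
\[
	i_* W = \xi^d \cdot a_n^* (a_{3*} W) + \xi^{d-1} \cdot a_n^* w
\]
for some $w \in \CH_0(J)$. Since $W$ is homologically trivial, $w$ has degree zero, and
hence $w \sim 0$. We may therefore take $R_* = r_* \circ (\xi^d \cdot a_n^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trigonal}]
Let $f \colon C \to \PP^1$ have degree three. Define $1$-cycles $W_1, W_2, W_3$ on $S_3$
by pushing forward the fundamental classes of $C$, $C$, and $\PP^1$ along the maps
\[
	x \mapsto x + 2e, \qquad x \mapsto f^* f(x) - x + e, \qquad t \mapsto f^* t.
\]
Their images under $a_{3*}$ are $C$, a translate of $C^-$, and zero. Thus
$W = W_1 - W_2 + W_3$ satisfies $a_{3*} W \sim \cer$. By \cite{Macdonald}, the homology of
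$S_3$ is torsion free, and $H^2(S_3, \QQ)$ is spanned by $a_3^* H^2(J, \QQ)$ and the class
of the divisor $p + S_2$, for $p \in C$. That divisor has degrees $1$, $2$, $1$ on $W_1$,
$W_2$, $W_3$. Hence $W$ is homologically trivial, and $W \sim R_* \cer$ by
Lemma~\ref{lem:retract}.

Suppose that $m \AJ(\cer) \in \Jalg(J)$; we have to show that $m \cer \sim 0$. The cycle
$mW$ has finite order in $\Griff_1(S_3)$, and $\AJ(mW) \in \Jalg(S_3)$. Because the group
of algebraically trivial classes is divisible, $mW \sim W'$ for a torsion class
$W' \in \CH^2(S_3)$. Choose a family of $1$-cycles over a curve $Y$ such that
$\Pic^0(Y) \to \Jalg(S_3)$ is onto. This map is then onto on torsion points as well, so
$\AJ(W') = \AJ(W'')$ for an algebraically trivial torsion class $W''$.
Theorem~\ref{thm:MS} gives $W' = W''$. Therefore $mW \sim 0$, and
$m \cer \sim a_{3*}(mW) \sim 0$.
\end{proof}

\section{The Abel--Jacobi invariant}
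\label{sec:invariant}

From now on, $C$ is either a Picard curve ($g = 3$) or a member of $\cT$ ($g = 4$). The
automorphism $\sigma(x,y) = (x, \omega y)$ has $g+2$ fixed points, and we take one of
them as the base point $e$. Put
\[
	\cO = \ZZ[\omega], \quad K = \QQ(\omega), \quad
	\lambda = \omega - \bar{\omega} = \sqrt{-3}, \quad H = H_1(C, \ZZ).
\]
We abbreviate $\cJ(J)$, $\Jalg(J)$, and $N(J)$ to $\cJ$, $\Jalg$, and $N$. Thus
$J = H_\RR / H$ and $\cJ = \Lambda^3 H_\RR / \Lambda^3 H$. For $t \in J$ and
$\eta \in \Lambda^2 H$, the point $t \wedge \eta \in \cJ$ is well defined. Exterior powers
of $H$, $H_\QQ$, and $H_\RR$ are always taken over $\ZZ$, $\QQ$, and $\RR$.

Letting $\omega$ act by $\sigma$ makes $H$ a free $\cO$-module of rank $g$, and $H_\RR$ a
vector space over $K \otimes \RR = \CC$. \emph{Complex scalars will always act on $H_\RR$
in this way.} The intersection pairing gives a Hermitian form
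\[
	h(u,w) = \langle u, \sigma w \rangle - \omega \langle u, w \rangle,
\]
linear in the first variable. The complex structure $I$ that $H_\RR$ carries as the
tangent space of $J$ commutes with $\sigma$ and preserves $h$. We get an orthogonal
decomposition $H_\RR = P \oplus \Pi$, where $I = i$ on $P$ and $I = -i$ on $\Pi$. The form
$h$ is positive on $P$ and negative on $\Pi$. If we identify $H_\RR$ with the
$\omega$-eigenspace $V$ of $\sigma$ on $H_\CC$, then $\Pi = V \cap F^0 H_\CC$; in
particular, $\Pi$ varies holomorphically with $C$.

We shall compute $\AJ(\cer)$ by pinching $C$ to a chain of tori, a topological version of
the degeneration in \cite{Ceresa}. Give a branch point of $C \to \PP^1$ the sign $+$ or
$-$ according to whether its local monodromy is $\sigma$ or $\sigma^{-1}$. Number the
branch points so that their signs are
\[
	(+,+,-,+,+) \quad \text{if $g = 3$}, \qquad (+,+,-,+,-,-) \quad \text{if $g = 4$}.
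\]
Choose nested discs $D_1 \subset \dotsb \subset D_{g-1}$ such that $D_j$ contains exactly
the first $j+1$ branch points. The monodromy along each $\partial D_j$ is nontrivial, so
its preimage is a single separating circle. Collapsing these circles turns $C$ into a
chain of surfaces $T_1, \dotsc, T_g$, each a cyclic triple cover of a sphere with three
branch points. Hence $T_j$ is equivariantly homeomorphic to $E$, with $\sigma$ acting by
$\omega$ for odd $j$ and by $\bar{\omega}$ for even $j$.

Let $a_j$ generate the $\cO$-module $H_1(T_j, \ZZ)$. Then $a_1, \dotsc, a_g$ is an
orthogonal basis of $H$, with $h(a_j, a_j) = (-1)^{j-1}$. The class of $C$ in
$\Lambda^2 H$ is
\[
	\theta = \theta_1 + \dotsb + \theta_g, \qquad
	\theta_j = (-1)^{j-1} a_j \wedge \sigma a_j.
\]
As a real torus, $J = T_1 \times \dotsb \times T_g$, and the fixed points of $\sigma$ on
$T_j$ are $0$ and $\pm a_j/\lambda$. Let $\cE$ be the identity component of the fixed
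locus of $\sigma$ on $\cJ$. It is the image of $(\Lambda^3 H_\RR)^\sigma$, and also the
image of the endomorphism $\Nm = 1 + \sigma + \sigma^2$ of $\cJ$.

\begin{prop} \label{prop:tau}
There are points $t_k = \pm a_k / \lambda$ of $J$ such that, modulo
$\cE + J \wedge \theta$, the point $\AJ(\cer)$ is congruent to
\[
	\tau = \begin{cases}
		t_2 \wedge \theta_1 & \text{if $g = 3$,} \\
		(t_2 + t_3) \wedge (\theta_1 + \theta_2) & \text{if $g = 4$.}
	\end{cases}
\]
\end{prop}

\begin{proof}
For any smooth map $\kappa \colon C \to J$, the $2$-cycle $\kappa_* C - (-\kappa)_* C$
bounds a $3$-chain. Integrating translation-invariant $3$-forms over this chain defines a
point $\nu(\kappa) \in \cJ$, which is fixed by $\sigma$ if $\kappa$ is equivariant. For
the embedding $\iota$ based at $e$, we have $\nu(\iota) = \AJ(\cer)$.

Suppose that $\kappa$ is equivariant and induces the identity on $H$. Translating
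$\kappa$ by the fixed point $-\kappa(e)$ changes $\nu(\kappa)$ by an element of
$J \wedge \theta$. Once $\kappa(e) = 0$, the difference $\iota - \kappa$ has a unique lift
$\varphi \colon C \to H_\RR$ with $\varphi(e) = 0$, and uniqueness makes $\varphi$
equivariant. Then $\nu(\kappa + r \varphi)$, for $0 \leq r \leq 1$, is a path of fixed
points from $\nu(\kappa)$ to $\nu(\iota)$. Thus
$\AJ(\cer) \equiv \nu(\kappa)$ modulo $\cE + J \wedge \theta$.

Let $p_k \in T_k$ be the point attached to $T_{k-1}$, and $q_k \in T_k$ the point attached
to $T_{k+1}$; set $p_1 = 0$ and $q_g = 0$. All these points are fixed by $\sigma$. Take
for the $k$-th component of $\kappa$ a smooth equivariant map $C \to T_k$ that collapses
the pieces before the $k$-th one to $p_k$, and those after it to $q_k$. Then $\kappa$ maps
the $j$-th piece with degree one onto the translate of $T_j$ by
$s_j = \sum_{k < j} q_k + \sum_{k > j} p_k$. With
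$\theta_{<k} = \sum_{j < k} \theta_j$ and $\theta_{>k} = \sum_{j > k} \theta_j$, we get
\[
	\nu(\kappa) = \sum_{j=1}^g 2 s_j \wedge \theta_j
		= \sum_{k=1}^g \bigl( 2 p_k \wedge \theta_{<k} + 2 q_k \wedge \theta_{>k} \bigr).
\]
Now $T_k \wedge \theta_k = 0$. Modulo $J \wedge \theta$, the terms with $k = 1$ and
$k = g$ therefore vanish, and the others become $t_k \wedge \theta_{<k}$, where
$t_k = 2(p_k - q_k)$. For $1 < k < g$, the points $p_k$ and $q_k$ are distinct, so
$t_k = \pm a_k/\lambda$. The assertion follows because $t_2 \wedge \theta_2 = 0$.
\end{proof}

The next proposition disposes of $\cE$. Its proof is the argument of Laga and Shnidman
\cite{LS}, which we include so as to cover both genera. It rests on a theorem of Schoen
\cite{Schoen1,Schoen2}: if $K$ acts on an abelian fourfold $A$ with multiplicities $(2,2)$
on the tangent space, and $V_A, \bar{V}_A$ are the eigenspaces of $K$ in $H_1(A, \CC)$,
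then the space of Weil classes $\Lambda^4 V_A \oplus \Lambda^4 \bar{V}_A$ is spanned by
classes of algebraic cycles.

\begin{prop} \label{prop:LS}
We have $\cE \subseteq \Jalg$, and $\cer$ has finite order in $\Griff_1(J)$.
\end{prop}

\begin{proof}
If $g = 4$, put $A = J$. If $g = 3$, put $A = J \times E$, with $\sigma$ acting on $E$ by
$\bar{\omega}$. Schoen's theorem applies to $A$ in both cases. For a $2$-cycle $S$ on $A$,
the family of $1$-cycles $c_1(L) \cap S$, with $L \in \Pic^0(A)$, shows that
$H^1(A, \QQ) \cap [S] \subseteq N(A)$. The cap products of Weil classes with $H^1(A, \CC)$
span $\Lambda^3 V_A \oplus \Lambda^3 \bar{V}_A = H_3(A, \CC)^\sigma$. Projecting to $J$,
we find that $U = (\Lambda^3 H_\QQ)^\sigma$ lies in $N$. This is the first assertion.

For the second, we use rational coefficients. Let $C = \sum_{s=0}^{g-1} C_{(s)}$ be the
decomposition of \cite{B-Chow}, in which $[n]_*$ acts on $C_{(s)}$ by $n^{2+s}$. Since $C$
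is trigonal, $C_{(s)} \sim 0$ for $s \geq 2$ by \cite{CvG}, and so $\cer \sim 2 C_{(1)}$.
Let $p$ be the product of $\frac{1}{3}(1 + \sigma + \sigma^2)$ with the Chow projector
onto $H_3(J)$ constructed in \cite{DM}. The two factors commute, so $p$ is an idempotent
correspondence. Its image in homology is $U$, and $p_* C_{(1)} = C_{(1)}$.

As $U \subseteq N$, there is a curve $Y$ and a correspondence $\alpha = p \circ \alpha$
from $Y$ to $J$ that maps $H_1(Y, \QQ)$ onto $U$. The polarization of
$\Lambda^3 H_\QQ$ induced by that of $H$ gives an isomorphism $H_3(J, \QQ) \to H^3(J, \QQ)$.
It is algebraic, being given by a multiple of the cube of the Poincar\'e divisor. The
adjoint of $\alpha_*$ with respect to the polarizations is therefore induced by a
correspondence $\beta_0$, and $\alpha \circ \beta_0$ acts invertibly on $U$. By the
Cayley--Hamilton theorem, there is a correspondence $\beta = \beta \circ p$ from $J$ to
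$Y$ such that $\varepsilon = p - \alpha \circ \beta$ is homologically trivial.

A homologically trivial self-correspondence of an abelian variety is nilpotent
\cite{Kimura}. For large $n$, we thus have
\[
	p = p - \varepsilon^n
		= \alpha \circ \beta \circ (p + \varepsilon + \dotsb + \varepsilon^{n-1}).
\]
Hence $C_{(1)}$ is the image under $\alpha$ of a homologically trivial zero-cycle on $Y$,
and $C_{(1)} \sim 0$.
\end{proof}

By \eqref{eq:translate}, we also have $J \wedge \theta \subseteq \Jalg$. Since
$3\tau = 0$, the two propositions and Theorem~\ref{thm:trigonal} give the following.

\begin{cor} \label{cor:criterion}
We have $3\cer \sim 0$. Moreover, $\cer \sim 0$ if and only if $\tau \in \Jalg$.
\end{cor}

\section{Curves of genus four}

In this section, $g = 4$. We first describe Hodge classes whose presence forces $\tau$
into $\Jalg$.

\begin{prop} \label{prop:plane}
Let $u_1, u_2 \in H$ satisfy $u_j \equiv a_j \bmod \lambda H$. If the plane
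$L = \CC u_1 + \CC u_2$ is stable under $I$, then $\cer \sim 0$.
\end{prop}

\begin{proof}
Put $n_1 = h(u_1, u_1)$. We have $n_1 \equiv 1 \bmod 3$ and
$h(u_2, u_1) \equiv 0 \bmod \lambda$. Replacing $u_2$ by $n_1 u_2 - h(u_2, u_1) u_1$
therefore changes neither $L$ nor the congruence, and makes $u_2$ orthogonal to $u_1$.
Put $n_2 = h(u_2, u_2)$, so that $n_2 \equiv -1 \bmod 3$, and consider
\[
	\eta = - n_2 \, u_1 \wedge \sigma u_1 - n_1 \, u_2 \wedge \sigma u_2 \in \Lambda^2 H.
\]
The vectors $u_j$ and $\sigma u_j / n_j$ form a symplectic basis of $L$ over $\RR$. Hence
$\eta$ is $-n_1 n_2$ times the bivector dual to the intersection pairing on $L$. It
follows that $\eta$ is a Hodge class exactly when $L$ is stable under $I$. Under our
hypothesis, \eqref{eq:translate} then gives $J \wedge \eta \subseteq \Jalg$.

If $u = a + \lambda w$ with $a, w \in H$, the relations $\lambda = \sigma - \sigma^2$ and
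$1 + \sigma + \sigma^2 = 0$ on $H$ yield
\begin{align*}
	u \wedge \sigma u - a \wedge \sigma a
		&= (a + \sigma a) \wedge \sigma^2 w - a \wedge w - \sigma a \wedge \sigma w
			+ 3 \, w \wedge \sigma w \\
		&= \Nm(w \wedge \sigma w - a \wedge w).
\end{align*}
Since also $3 \, u \wedge \sigma u = \Nm(u \wedge \sigma u)$, we obtain
$\theta_1 + \theta_2 = \eta + \Nm(\zeta)$ for some $\zeta \in \Lambda^2 H$. The point
$t = t_2 + t_3$ is fixed by $\sigma$, and so
\[
	\tau = t \wedge \eta + \Nm(t \wedge \zeta) \in J \wedge \eta + \cE \subseteq \Jalg.
\]
Now apply Corollary~\ref{cor:criterion}.
\end{proof}

To produce such planes, we use the transversality argument of Green \cite[\S5]{CHM}, which
Colombo and Pirola \cite{CP} applied to non-simple Jacobians.

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts \textup{(a)} and \textup{(b)}]
Part (a) is contained in Corollary~\ref{cor:criterion}. For (b), let $\cB$ be the
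universal cover of the space $M_{0,6}$ of numbered branch points; the map
$M_{0,6} \to \cT$ is surjective with finite fibers. Moving the discs $D_j$ along with the
branch points identifies $H$, $h$, the $a_j$, and $\tau$ at all points of $\cB$. The plane
$\Pi$ defines a holomorphic period map from $\cB$ to the four-dimensional manifold
$\mathcal{D}$ of negative planes in $H_\RR$. By the Torelli theorem its fibers are
countable, so it is an immersion on a dense open set. Fix a point $b$ of that set.

For a plane $L \subset H_\RR$ of signature $(1,1)$, the condition that $L$ be stable under
$I$ defines the two-dimensional complex submanifold
\[
	\mathcal{D}_L = \bigl\{ \Pi \in \mathcal{D} :
		\Pi = (\Pi \cap L) \oplus (\Pi \cap L^\perp) \bigr\}.
\]
The tangent space of $\mathcal{D}$ at $\Pi_b$ is $\Hom(\Pi_b, P_b)$, and the image of
$T_b \cB$ is a hyperplane in it. Choose a homomorphism $\phi$ of rank one outside this
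hyperplane. Let $L_0$ be the sum of the image of $\phi$ and the orthogonal complement of
$\ker \phi$ in $\Pi_b$. Then $\mathcal{D}_{L_0}$ passes through $\Pi_b$ and has $\phi$ as a
tangent vector. The period map is thus transverse to $\mathcal{D}_{L_0}$ at $b$.

A plane $L$ close to $L_0$ has the form $\gamma L_0$, with $\gamma$ close to the identity
in the unitary group of $h$, and $\mathcal{D}_L = \gamma \mathcal{D}_{L_0}$. By
transversality, the preimage of $\mathcal{D}_L$ in $\cB$ has a one-dimensional component
that passes close to $b$. We can take $L = \CC u_1 + \CC u_2$ with
$u_j \in a_j + \lambda H$, by choosing the $u_j$ within bounded distance of large
multiples of two basis vectors of $L_0$. Proposition~\ref{prop:plane} then shows that
$\cer \sim 0$ at every point of that component.

Finally, the preimage of $\mathcal{D}_L$ is the locus where the class $\eta$ in the proof
of that proposition is a Hodge class. Each of its components therefore maps onto an
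algebraic subvariety of $M_{0,6}$, by \cite{CDK}. Only countably many planes $L$ occur,
and (b) follows.
\end{proof}

Part (c) will be deduced from the case of Picard curves.

\section{Picard curves}
\label{sec:picard}

Let $g = 3$. Use the basis $a_1, a_2, a_3$ to define coordinates $v_1, v_2, v_3$ and a
determinant on $H_\RR = \CC^3$. A \define{period vector} of $C$ is a generator $v_C$ of
the line $\Pi$. Modulo $\lambda$, the form $h$ becomes a symmetric bilinear form over
$\cO/\lambda = \FF_3$, whose quadratic form is the reduction of
\[
	q = v_1^2 - v_2^2 + v_3^2.
\]
We call a quadratic form with coefficients in $\cO$ \define{distinguished} if it is
congruent modulo $\lambda$ to $\pm (v_1 v_3 + c q)$ for some $c \in \ZZ$. In the
coordinates $X = v_1 + v_3$, $Y = v_1 - v_3$, $Z = v_2$ on $H/\lambda H$, we have
$q = -(X^2 + Y^2 + Z^2)$, and the reductions of the distinguished forms are
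\begin{equation} \label{eq:pairs}
	\pm (X^2 - Y^2), \qquad \pm (Y^2 - Z^2), \qquad \pm (Z^2 - X^2).
\end{equation}
Their linear factors are the twelve forms $\pm v_1$, $\pm v_3$, and
$\pm v_1 \pm v_2 \pm v_3$. These are exactly the forms $h(v,u)$ with
$u \in H/\lambda H$ and $q(u) = 1$. Every isometry of $H/\lambda H$ is a signed
permutation of $X, Y, Z$, because it permutes the six vectors with $q = -1$. The notion
of a distinguished form is therefore independent of our choices.

As in the work of Harris \cite{Harris}, we test $\tau$ against the holomorphic $3$-form of
$J$. To each $\delta \in \Lambda^3 H_\RR$ we attach a quadratic form $Q_\delta$ on $\CC^3$,
depending $\RR$-linearly on $\delta$, by the rule
\[
	Q_{a \wedge b \wedge c}(v) =
		\det(v,a,b) \, h(v,c) + \det(v,b,c) \, h(v,a) + \det(v,c,a) \, h(v,b).
\]
With respect to $I$, the form $\det(v_C, -, -)$ has type $(2,0)$, and $h(v_C, -)$ has type
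$(1,0)$. Thus $\delta \mapsto Q_\delta(v_C)$ is a nonzero holomorphic $3$-form on $J$; in
particular, it vanishes on $N$. For $\gamma$ in the unitary group of $h$ and
$u, w \in H_\RR$, the definition gives
\begin{equation} \label{eq:Q}
\begin{gathered}
	Q_{\gamma \delta}(\gamma v) = \det(\gamma) \, Q_\delta(v), \qquad
	Q_{\sigma \delta} = \omega \, Q_\delta, \\
	Q_{w \wedge u \wedge \sigma u}(v) = \lambda \det(v,u,w) \, h(v,u).
\end{gathered}
\end{equation}

\begin{lem} \label{lem:conic}
If $\delta \in \Lambda^3 H_\QQ$ represents $\tau$, then $Q_\delta$ is distinguished. We
have $\cer \sim 0$ if and only if $Q_\delta$ is distinguished for some $\delta \in N$.
\end{lem}

\begin{proof}
Let $M$ be the module of quadratic forms with coefficients in $\cO$. We claim that
\begin{equation} \label{eq:image}
	Q(\Lambda^3 H) = \cO q + \lambda M.
\end{equation}
For $a, b, c \in H$, Cramer's rule shows that
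$Q_{a \wedge b \wedge c} \equiv \det(a,b,c) \, q \bmod \lambda$, which gives one
inclusion. By \eqref{eq:Q}, the left-hand side is an $\cO$-module containing
$\lambda v_j v_k$ for $j \neq k$. It also contains $Q_{a_1 \wedge a_2 \wedge a_3} = q$.
Replacing $a_j$ by $\sigma a_j$ in this expression gives $\omega q \pm \lambda v_j^2$, and
the claim follows.

The kernel of $Q$ on $\Lambda^3 H_\QQ$ therefore has dimension $20 - 12 = 8$. By
\eqref{eq:Q}, it contains the two-dimensional space $(\Lambda^3 H_\QQ)^\sigma$. It also
contains $H_\QQ \wedge \theta$, because
$Q_{w \wedge \theta}(v) = \lambda \det(v,v,w) = 0$. The kernel is thus the direct sum of
these two spaces, and so it lies in $N$.

Up to sign, $\tau$ is represented by $\delta_0 = (a_2/\lambda) \wedge \theta_1$, and
$Q_{\delta_0} = v_1 v_3$ by \eqref{eq:Q}. In view of \eqref{eq:image}, the form $Q_\delta$
is distinguished exactly when $\delta \in \pm \delta_0 + \Lambda^3 H + \ker Q$. This
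proves the first assertion. The torsion point $\tau$ lies in $\Jalg$ if and only if it
has a representative in $N$, so the second assertion follows from
Corollary~\ref{cor:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:picard}]
The order of $\cer$ divides $3$ by Corollary~\ref{cor:criterion}. Since $h$ is unimodular,
every $\cO$-linear map $H \to \cO = H_1(E, \ZZ)$ has the form $h(-,u)$ with $u \in H$. It
is induced by a morphism $\pi \colon C \to E$ with $\pi \circ \sigma = \omega \pi$ if and
only if it vanishes on $\Pi$, that is, if and only if $u \in P$. Pushing forward $\theta$
shows that $\deg \pi = h(u,u)$.

(a) Let $u \in H \cap P$ satisfy $h(u,u) \equiv 1 \bmod 3$. Modulo $\lambda$, one of the
forms in \eqref{eq:pairs} factors as $h(v,u) \, h(v,u')$, and inspection shows that
$h(u,u') = 0$. The linear form $h(v,u')$ thus vanishes at $u$, so it is the reduction of
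$\det(v,u,w)$ for some $w \in H$. Put $\delta = (w/\lambda) \wedge u \wedge \sigma u$. Then
$Q_\delta$ is distinguished by \eqref{eq:Q}. Because $u \in P$, the class
$u \wedge \sigma u$ is a Hodge class, and $\delta \in N$ by \eqref{eq:translate}.
Lemma~\ref{lem:conic} gives $\cer \sim 0$.

(b) Suppose that $\cer \sim 0$, and choose $\delta \in N$ with $Q_\delta$ distinguished.
The Hodge group $G$ of $J$ is contained in the unitary group of $h$, and preserves $N$. By
\eqref{eq:Q}, the form $Q_\delta$ vanishes on the orbit $G(\RR) v_C$.

The Lie algebra $\mathfrak{g}$ of $G(\RR)$ contains $I$. Write
$\mathfrak{g} = \mathfrak{k} \oplus \mathfrak{p}$, where $\mathfrak{k}$ commutes and
$\mathfrak{p}$ anticommutes with $I$. Evaluation at $v_C$ embeds $\mathfrak{p}$ into $P$,
and turns $\operatorname{ad} I$ into multiplication by $2i$. Its image $P'$ is therefore a
complex subspace of $P$, stable under $\mathfrak{k}$. It follows that
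$L = \Pi \oplus P'$ is stable under $\mathfrak{g}$, and that the orbit of the point
$\Pi$ is open in $\PP(L)$. Thus $Q_\delta$ vanishes on $L$, and $P' \neq P$. If $P'$ were
zero, $I$ would be central in $\mathfrak{g}$; then $G$ would be a torus and $J$ of CM type.
So $P'$ is a line.

The derived algebra $[\mathfrak{g}, \mathfrak{g}]$ annihilates the invariant line
$L^\perp \subset P$. It contains $\mathfrak{p} = [I, \mathfrak{p}]$, whose common kernel is
$L^\perp$. Hence $L^\perp$ is the common kernel of $[\mathfrak{g}, \mathfrak{g}]$, and is
defined over $\QQ$. Write $L^\perp \cap H = \cO u$. By Gauss's lemma, $h(v,u)$ divides
$Q_\delta$ in $\cO[v_1, v_2, v_3]$. Its reduction is then a linear factor of a form in
\eqref{eq:pairs}, so $h(u,u) \equiv 1 \bmod 3$. The vector $u$ gives the required
morphism.

(c) Let $U = \{ \delta \in \Lambda^3 H_\QQ : Q_\delta(v_C) = 0 \}$, a subspace containing
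$N$. By \eqref{eq:image}, every quadratic form over $K$ is of the form $Q_\delta$. In view
of Lemma~\ref{lem:conic}, it is enough to show that $U = N$.

A maximal torus of the unitary group that is defined over $\QQ$ and contains $G$ gives a
product of CM fields $F \subseteq \End(J) \otimes \QQ$ of dimension six, with
$\sigma \in F$. Choose eigenvectors $e_1, e_2, e_3 \in V$ for $F$, such that $e_1, e_3$
have type $(-1,0)$ and $e_2$ has type $(0,-1)$. The automorphisms of $\CC$ permute the six
lines spanned by the $e_j$ and the $\bar{e}_j$. They respect complex conjugate pairs, and
they preserve or interchange $V$ and $\bar{V}$.

Since $U$ is stable under $F^\times$, the space $U_\CC$ is spanned by monomials in the
$e_j$ and $\bar{e}_j$, and $e_1 \wedge e_3 \wedge \bar{e}_2$ is not among them. Up to
complex conjugation, a monomial in $U_\CC$ is of one of three kinds.
\begin{itemize}
\item The monomial $e_1 \wedge e_2 \wedge e_3$ is invariant under $\sigma$, and so lies
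in $N_\CC$ by Proposition~\ref{prop:LS}.
\item A monomial divisible by $e_j \wedge \bar{e}_j$ lies in $N_\CC$ by
\eqref{eq:translate}. Indeed, all conjugates of $e_j \wedge \bar{e}_j$ have type
$(-1,-1)$, so it is a linear combination of Hodge classes.
\item Suppose that $e_j \wedge e_k \wedge \bar{e}_l \in U_\CC$, with $j, k, l$ distinct.
Up to complex conjugation, each of its conjugates is a multiple of some
$e_{j'} \wedge e_{k'} \wedge \bar{e}_{l'}$ with $l' \neq 2$, and hence with
$2 \in \{j', k'\}$. All conjugates of $e_j \wedge e_k$ thus have type $(-1,-1)$, and
\eqref{eq:translate} applies again.
\end{itemize}
This proves that $U = N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For the first two curves, it suffices by Lemma~\ref{lem:conic} to show that no
distinguished form vanishes at $v_C$.

The curve $y^3 = x^4 + x$ has the automorphism $\rho(x,y) = (\omega x, \zeta_9 y)$, where
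$\zeta_9^3 = \omega$. The characteristic polynomial of $\rho$ on the $\cO$-module $H$ is
$T^3 - \omega$, which is irreducible over $K$, and $v_C$ is an eigenvector. A quadratic
form over $K$ that vanishes at $v_C$ therefore vanishes on all three eigenlines. Such
forms make up a three-dimensional space, which contains $\det(v, \rho v, w)$ for every
$w \in H$. Since $(\zeta_9 - 1)/\lambda$ is not an algebraic integer, $\rho$ has order
three on $H/\lambda H$. After changing some signs, it permutes $X, Y, Z$ cyclically. The
reductions of the forms $\det(v, \rho v, w)$ then span the three-dimensional space with
basis
\[
	X^2 - YZ, \qquad Y^2 - ZX, \qquad Z^2 - XY.
\]
Every form over $\cO$ that vanishes at $v_C$ must reduce into this space, which contains
none of the forms in \eqref{eq:pairs}.

The curve $y^3 = x^4 + 1$ has the automorphism $\rho(x,y) = (ix, y)$. The differential
$dx/y$ spans the one-dimensional eigenspace of $\sigma$ on $H^0(C, \Omega^1)$, and $\rho$
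multiplies it by $i$. Hence $v_C$ is an eigenvector of $\rho$ for the simple eigenvalue
$-i$, and may be taken over $K(i)$. Reduction modulo $\lambda$ gives a point of
$\PP^2(\FF_9)$. It is not defined over $\FF_3$, because $i \notin \FF_3$, and it lies on
the conic $q = 0$, because $\rho$ is an isometry and $i^2 \neq 1$. But a form in
\eqref{eq:pairs} vanishes on that conic only at the points $(\pm 1 : \pm 1 : 1)$.

For the last family, put $A = (x-1)^3 (x-s+3)$ and $B = (x+1)^3 (x-s-3)$. These
polynomials are coprime, and $A - B = 2(3s x^2 + 8x + s)$. On $C$ we thus have
$AB(A-B) = 2 (x^2-1)^3 y^3$. The formulas
\[
	x' = A/B, \qquad y' = 2^{1/3} (x^2-1) y / B
\]
define an equivariant morphism of degree four from $C$ to the curve
$y'^3 = x'(x'-1)$, which is $E$. Theorem~\ref{thm:picard}(a) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part \textup{(c)}]
We return to $g = 4$. For each of the countably many $\delta \in \Lambda^3 H_\QQ$ that
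represent $\tau$, let $\cB_\delta \subseteq \cB$ be the closed analytic subset on which all
holomorphic $3$-forms of $J$ vanish on $\delta$. By Corollary~\ref{cor:criterion}, a point
with $\cer \sim 0$ lies in some $\cB_\delta$. We have to rule out that $\cB_\delta = \cB$.

Let the two branch points outside $D_3$ come together. The stable limit of $C$ is the
union of $T_4$ and a Picard curve $C'$, meeting in one point, with
$H_1(C', \ZZ) = \cO a_1 + \cO a_2 + \cO a_3$. The Hodge structure on $H$ converges to that
of the product of $T_4$ with the Jacobian of $C'$. Let $\delta'$ be the projection of
$\delta$ to $\Lambda^3 H_1(C', \QQ)$. If $\cB_\delta = \cB$, then $Q_{\delta'}(v_{C'}) = 0$
by continuity. Now $\delta'$ represents
\[
	t_2 \wedge \theta_1 + t_3 \wedge (\theta_1 + \theta_2 + \theta_3),
\]
and the second summand has a representative in the kernel of $Q$. By
Lemma~\ref{lem:conic}, the form $Q_{\delta'}$ is distinguished, and hence nonzero. On the
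other hand, we are free to move the five branch points of $C'$. By the Torelli theorem,
the resulting period vectors fill an open subset of $\PP^2$, on which $Q_{\delta'}$ cannot
vanish identically. Therefore $\cB_\delta \neq \cB$.
\end{proof}

\end{document}
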